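\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Un}{\operatorname{U}}
\newcommand{\gb}{\bar{g}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Xc}{\mathcal{X}}
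\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Density of asymptotic cones of shrinkers]{The asymptotic cones of shrinking\\ Ricci solitons are dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every closed Riemannian manifold can be approximated, in the Gromov--Hausdorff sense and in any given range of homotopy groups, by the cross-section of the asymptotic cone of a complete shrinking Ricci soliton with one end. These cross-sections are therefore dense among compact length spaces, and every finitely presented group is the fundamental group of one of them.
\end{abstract}
\maketitle

\section{Introduction}
An asymptotically conical shrinking Ricci soliton describes an isolated singularity of the Ricci flow, and its cone describes the space which the flow leaves behind. Kotschwar and Wang \cite{KW1} proved that the cone determines the soliton near infinity. To classify these solitons, one must therefore decide which cones arise.

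The known results suggest that these cones are very special. Kotschwar and Wang showed in \cite{KW2} that the cross-section is real-analytic and that its isometries act on the end of the soliton. The cone of a complete nonflat shrinker has positive scalar curvature \cite{CLY}, and Li, Yan, and Zhang \cite{LYZ} have shown that such a shrinker is isolated if it has no infinitesimal deformations. The examples point the same way. Those of Feldman--Ilmanen--Knopf \cite{FIK}, Dancer--Wang \cite{DW}, and Yang \cite{Yang} are K\"ahler, as are the recent toric shrinkers of \cite{WZhu}. The non-K\"ahler examples of Angenent--Knopf \cite{AK} are asymptotic to cones over products of two spheres.

We will show that, once the dimension is allowed to grow, neither the coarse geometry nor the low-degree topology of the cross-section is restricted at all.

By a \emph{shrinker} we mean a connected $(M,g,f)$ with $\Rc(g)+\nabla\nabla f=g/2$. For a closed manifold $(\Sigma,g_\Sigma)$, write $\Cc^\Sigma$ for the cone with metric $dr^2+r^2g_\Sigma$. As in \cite{KW1}, an end of $M$ is \emph{asymptotic to $\Cc^\Sigma$} if it can be identified with some $(a,\infty)\times\Sigma$ so that the blow-downs of $g$ by the dilations converge to the conical metric in $C^2_{\mathrm{loc}}$. A map of metric spaces is an \emph{$\varepsilon$-approximation} if it changes distances by at most $\varepsilon$ and has $\varepsilon$-dense image.

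\begin{theorem}\label{thm:main}
Let $(Y,g_Y)$ be a closed connected Riemannian manifold of positive dimension, and let $\varepsilon>0$ and $\ell\in\mathbb{N}$. There is a complete shrinker $(M,g,f)$ with exactly one end, asymptotic to a cone $\Cc^\Sigma$, and a continuous $\varepsilon$-approximation $(\Sigma,g_\Sigma)\to(Y,g_Y)$ which induces isomorphisms on $\pi_j$ for all $j\leq\ell$.
\end{theorem}

Closed Riemannian manifolds are dense among compact length spaces \cite{Cas}. Also, a finite complex has, in any given range, the homotopy groups of the boundary of its regular neighborhood in a Euclidean space of high dimension. This gives the following consequence.

\begin{corollary}
The cross-sections of the asymptotic cones of complete one-ended shrinkers are Gromov--Hausdorff dense among compact length spaces. Every finitely presented group is the fundamental group of such a cross-section.
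\end{corollary}

By a theorem of Stolarski \cite{Sto}, each of these solitons models a singularity of a Ricci flow on a closed manifold. Their dimension is large and depends on $Y$, $\varepsilon$, and $\ell$, so the theorem says nothing about the classification in a fixed dimension such as four.

Theorem 1.2 of \cite{KW2} embeds $\Isom(\Sigma,g_\Sigma)$ in $\Isom(M,g)$ when the fundamental group of the end surjects onto that of $M$. Our examples show that this hypothesis cannot be dropped, even if there is only one end.

\begin{theorem}\label{thm:isom}
The shrinker in Theorem \ref{thm:main} can be chosen so that
\[
\dim\Isom(M,g)<\dim\Isom(\Sigma,g_\Sigma).
\]
\end{theorem}

The construction starts from an intersection of Hermitian quadrics, divided by a torus. In high dimensions such a manifold is an approximate shrinker, uniformly out to infinity. We correct it to an exact shrinker when its coefficients solve an explicit cubic matrix equation, and then find enough solutions of that equation to encode a triangulation of $Y$.

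Several ingredients come from elsewhere. The passage from large spheres to Gaussian weights appears in Section 6 of \cite{Per}. The cores of our models are torus bundles of the kind studied by Wang--Ziller \cite{WZ}, and the topological richness of intersections of quadrics is known from \cite{BM}. The proof of our Schauder estimate follows the interpolation method of \cite{CD} and \cite{Lun}. The use of a substitute cokernel is standard in gluing constructions; see \cite{KKM} for conical shrinkers of the mean curvature flow.

\section{The shrinker associated to a system of quadrics}\label{sec:setup}
Let $V=V_1\oplus\cdots\oplus V_d$ be a sum of nonzero Hermitian vector spaces, which we call \emph{blocks}. The torus $\TT=(S^1)^d$ acts on $V$, with weight the standard basis vector $e_\alpha\in\ZZ^d$ on $V_\alpha$. Let $\Ic$ be a finite set, and let $c_i\in\ZZ^d$, $i\in\Ic$, be further weights which span $\RR^d$. Let $\Gamma$ be a finite group which acts unitarily on each block and permutes $\Ic$, with $c_{\gamma i}=c_i$.

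Denote by $\Hc$ the space of tuples $B=(B_i)_{i\in\Ic}$ of block-diagonal Hermitian endomorphisms of $V$ with $B_{\gamma i}=\gamma B_i\gamma^{-1}$. Inner products and traces will always be the real ones, and $\{A,A'\}=AA'+A'A$. We call $B$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] Whenever $z\neq0$, $t\geq0$, and $\ip{B_iz,z}\leq t$ for all $i$, the vectors $B_iz$ for which equality holds are linearly independent over $\RR$.
\item[(A2)] The weights $c_i$ for which $B_i$ is negative definite generate $\ZZ^d$.
\end{enumerate}
Both conditions are open.

Put $(c,c')_0=c^{\top}(\sum_ic_ic_i^{\top})^{-1}c'$ and $\gamma_{ij}=(c_i,c_j)_0$. The matrix $(\gamma_{ij})$ is an orthogonal projection, so $\sum_j\gamma_{ij}^2=\gamma_{ii}$. Let $S_i$ and $\Lambda$ act on $V_\alpha$ as the scalars $(c_i,e_\alpha)_0^2$ and $(e_\alpha,e_\alpha)_0$. Define $\Psi:\Hc\to\Hc$ by
\begin{equation}\label{eq:psi}
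\Psi_i(B)=B_i^2-S_i+\Lambda B_i+\sum_j\gamma_{ij}^2(B_j-B_i)-\frac14\sum_j\{B_j,\{B_j,B_i\}\}.
\end{equation}

For $m\geq1$, write points of $(\CC^m)^{\Ic}\oplus V$ as $X=((x_i),z)$, and let $\TT$ act on $x_i$ with weight $c_i$. Set
\[
F_i(X)=|x_i|^2+\ip{B_iz,z},\qquad t_i=4m+2\tr B_i+4\gamma_{ii}-4,
\]
and
\[
M_{B,m}=\{F_i=t_i\text{ for all }i\}/\TT,\qquad
\Sigma_{B,m}=\{|X|=1,\ F_i=0\text{ for all }i\}/\TT.
\]
Suppose $B$ is admissible. At any $X\neq0$ where the $F_i$ have a common value $t\geq0$, their gradients are independent by (A1), and $\TT$ acts freely by (A2). Thus $\Sigma_{B,m}$ is smooth. Since $t_i/t_j\to1$, so is $M_{B,m}$ for large $m$.

Both carry the quotients of the induced metrics, and we denote the metric of $M_{B,m}$ by $\gb$. The manifold $M_{B,m}$ is connected, since $z$ ranges over a star-shaped set. Its blow-downs converge smoothly, away from the vertex, to the cone over $\Sigma_{B,m}$. An object will be called \emph{invariant} if it is preserved by $\Un(m)^{\Ic}\rtimes\Gamma$.

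\begin{theorem}\label{thm:exist}
Suppose $B^\circ\in\Hc$ is admissible, $\Psi(B^\circ)=0$, and $d\Psi(B^\circ)$ is invertible. Then, for all large $m$, there are $B^m\in\Hc$ and an invariant complete shrinker metric $g$ on $M_{B^m,m}$ whose curvature tends to zero at infinity. Moreover, $B^m\to B^\circ$ and $\sup|g-\gb|_{\gb}\to0$ as $m\to\infty$.
\end{theorem}

For a single quadric with $V=\CC$ and $c_1=1$, we have $\Psi=-(B-1)^2(B+1)$. The simple root gives a shrinker on the tautological line bundle of $\CC P^{m-1}$, as in \cite{FIK}. We will need much larger systems. Let $\sigma_1,\sigma_2,\sigma_3$ denote the Pauli matrices.

\begin{proposition}\label{prop:design}
Given $(Y,g_Y)$ and $\varepsilon>0$, there are data as above, and $B^\circ$ as in Theorem \ref{thm:exist}, with the following properties.
\begin{enumerate}
\item[(1)] There are $q\geq1$ blocks equal to $\CC^2$, and $\Gamma$ is the product of $q$ copies of the group generated by $\sigma_1$ and $\sigma_2$, one for each of these blocks. It acts nontrivially on $\Ic$, through $\Gamma/\{\pm1\}^q=\ZZ_2^{2q}$.
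\item[(2)] At least $2q+1$ indices are fixed by $\Gamma$, have weight $(2,\ldots,2)$, and have $B_i^\circ$ negative definite.
\item[(3)] For all $B$ in a neighborhood of $B^\circ$ and all $m\geq2$, the group $\ZZ_2^{2q}$ permutes the components of $\Sigma_{B,m}$ simply transitively. Each component has a continuous $\varepsilon$-approximation to $Y$ which induces isomorphisms on $\pi_j$ for $j\leq2m-2$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:exist} and Proposition \ref{prop:design}]
Apply the proposition with $\varepsilon/2$. Let $(M',g)$ be the resulting shrinker, for a large $m$ divisible by $2^q$. By \cite{MW}, a complete shrinker whose Ricci curvature tends to zero is asymptotic to a cone along each end. Fix an end. Let $\Cc^\Sigma$ be its cone and $\Sigma'$ the corresponding component of $\Sigma_{B^m,m}$.

The identity from $(M',g)$ to $(M',\gb)$ is $(1+o(1))$-bi-Lipschitz as $m\to\infty$. Its blow-downs subconverge to a homeomorphism of the punctured cones which changes lengths and the radial function by factors $1+o(1)$. After the conformal change by $r^{-2}$, this is a $(1+o(1))$-bi-Lipschitz map $\RR\times\Sigma\to\RR\times\Sigma'$ which moves the first coordinate by $o(1)$. Restricting it to $\{0\}\times\Sigma$ and projecting gives a homotopy equivalence $\Sigma\to\Sigma'$. This is an $o(1)$-approximation, because $\operatorname{diam}\Sigma'$ is bounded independently of $m$. So $\Sigma$ has the required map to $Y$.

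It remains to make $\ZZ_2^{2q}$ act freely on $M'$. Write $\CC^m=(\CC^2)^{\otimes q}\otimes\CC^{m/2^q}$, with one factor $\CC^2$ for each of the $q$ blocks $V_\alpha$ in (1). For $j=1,2$, compose the generator $\sigma_j\in\Gamma$ belonging to $V_\alpha$ with the element of $\Un(m)^{\Ic}$ which acts on $x_i$ by $\sigma_j^{c_{i\alpha}}$ in the factor belonging to $V_\alpha$. We obtain $2q$ involutions. Those of different blocks commute. The commutator of the two belonging to $V_\alpha$ is the element $-1$ of the $\alpha$th circle of $\TT$. Hence they generate an isometric action of $\ZZ_2^{2q}$ on $M'$.

These involutions fix the vectors $x_{i_0},\ldots,x_{i_{2q}}$ given by (2), none of which vanishes on $M'$. Compose the $k$th involution with $x_{i_k}\mapsto-x_{i_k}$. Every nontrivial group element now fixes $x_{i_0}$ and negates some $x_{i_k}$. No element of $\TT$ does this, so the action is free. It is simply transitive on the ends. After averaging the potential, the quotient is a complete shrinker with one end, asymptotic to $\Cc^\Sigma$.
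\end{proof}

\section{A Schauder estimate independent of the dimension}
In this section, $(M,g)$ is any complete manifold of bounded geometry, and $f$ is a function for which
\[
E=\Rc+\nabla\nabla f-\frac g2
\]
is bounded together with all its derivatives. We write $\Delta_f=\Delta-\nabla_{\nabla f}$.

All pointwise norms are Hilbert--Schmidt norms. The symbol $A*A'$ stands for a bounded number of contractions in which an index of $A$ is only ever paired with an index of $A'$. Thus $|A*A'|\leq C|A||A'|$ with $C$ independent of the dimension. The Ricci and Bianchi identities give
\begin{equation}\label{eq:comm}
\nabla\Delta_fT=\Big(\Delta_f-\frac12\Big)\nabla T+E*\nabla T+\Rm*\nabla T+\nabla E*T.
\end{equation}
Here the traces of the curvature have been absorbed into $E$: the tensor $\operatorname{div}\Rm-\Rm(\nabla f)$ is an antisymmetrization of $\nabla E$.

For an integer $j\geq0$, set $\|T\|_j=\sum_{l\leq j}\|\nabla^lT\|_{L^\infty}$ and
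\[
[T]=\sup_{0<s\leq1}s^{-1/2}\inf_{T=T'+T''}\big(\|T'\|_0+s\|T''\|_1\big),\qquad
\|T\|_{j+1/2}=\sum_{l\leq j}[\nabla^lT].
\]
On a fixed manifold these are equivalent to the usual H\"older norms. Multiplying decompositions shows that $\|A*A'\|_a\leq C_a\|A\|_a\|A'\|_a$, independently of the dimension.

\begin{proposition}\label{prop:schauder}
Let $T$ be a bounded tensor of rank at most three which satisfies $\Delta_fT=S+a*\nabla T+b*T$. If $\|\Rm\|_3+\|E\|_3+\|a\|_1+\|b\|_1\leq K$, then
\[
\|T\|_{5/2}\leq C(K)\big(\|S\|_{1/2}+\|T\|_0\big).
\]
\end{proposition}
\begin{proof}
Pulling back by the flow of $\nabla f$ turns $\partial_t-\Delta_f$ into a uniformly parabolic operator whose coefficients have bounded derivatives on bounded time intervals. The classical theory thus provides the semigroup $P_t=e^{t\Delta_f}$ on bounded tensors, the maximum principle, and the finiteness of $\|T\|_1$. What we have to control is the size of the constants.

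By \eqref{eq:comm}, $U=P_tS$ satisfies
\[
(\partial_t-\Delta_f)|\nabla^jU|^2\leq-2|\nabla^{j+1}U|^2+C\sum_{l\leq j}|\nabla^lU|^2,\qquad j\leq3.
\]
For $i\in\{0,1\}$, apply the maximum principle to $\sum_{j\leq3}2^{-j}t^{(j-i)_+}|\nabla^jU|^2$ on $0<t\leq1$. With the semigroup property, this gives
\[
\|P_tS\|_j\leq Ce^{Ct}t^{-(j-i)/2}\|S\|_i,\qquad i\leq j\leq3.
\]
Decomposing $S$ at the scale $s=\min\{\sqrt t,1\}$, we also get $\|P_tS\|_j\leq Ce^{Ct}t^{1/4-j/2}[S]$ for $j=2,3$.

For large $\lambda$, let $R_\lambda=(\lambda-\Delta_f)^{-1}=\int_0^\infty e^{-\lambda t}P_t\,dt$, and split the integral at $t=s^2$. The first part of $R_\lambda S$ is bounded in $\|\cdot\|_2$ by $Cs^{1/2}[S]$, and the second in $\|\cdot\|_3$ by $Cs^{-1/2}[S]$. The same two parts are bounded in $\|\cdot\|_1$ and $\|\cdot\|_2$ by $Cs^{\pm1/2}\lambda^{-1/4}\|S\|_0$. Hence
\[
\|R_\lambda S\|_{3/2}\leq C\lambda^{-1/4}\|S\|_0,\qquad\|R_\lambda S\|_{5/2}\leq C\|S\|_{1/2}.
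\]
Now $T=R_\lambda(\lambda T-S-a*\nabla T-b*T)$. With $\lambda=\lambda(K)$ large, the first estimate gives $\|T\|_{3/2}\leq C(\|S\|_0+\|T\|_0)$. The second then gives the claim.
\end{proof}

\section{The soliton equation on the model}
We return to the manifolds $(M_{B,m},\gb)$. In this section and the next, $B$ ranges over a compact neighborhood of $B^\circ$ consisting of admissible tuples, $m$ is large, and constants are independent of $B$ and $m$. Write
\[
N=2m,\qquad u=|z|^2,\qquad\rho^2=1+\frac uN,\qquad\zeta=\frac z{\sqrt{2N}}.
\]
Choose $\zeta_0>0$ so that $|\ip{B_i\zeta,\zeta}|\leq1/2$ for $|\zeta|\leq\zeta_0$. Let $\chi$ be a cutoff function of $|\zeta|$, equal to $1$ near $0$ and supported in $|\zeta|<\zeta_0$. Our approximate potential is
\[
f=\frac{|X|^2}4-\frac\chi2\ip{\Xi\zeta,\zeta},\qquad\Xi=3\Lambda-\sum_jB_j^2-\sum_j(3\gamma_{jj}-1)B_j.
\]
The symbols $\nabla$, $\Rm$, and $E$ will refer to $\gb$ and $f$. For a symmetric tensor $h$, put $\Rm(h)_{ab}=R_{acbe}h_{ce}$ and $Lh=\Delta_fh+2\Rm(h)$.

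\begin{lemma}\label{lem:geom}
For each $j\geq0$,
\begin{gather*}
|\nabla^j\Rm|\leq C_j\rho^{-2},\qquad|\nabla^jE|\leq C_jN^{-1/2}\rho^{-2},\\
|\nabla^{j+1}u|\leq C_j\sqrt{1+u},\qquad|\nabla^j(\Delta_fu+u)|\leq C_j.
\end{gather*}
Moreover, $2\ip{\Rm(h),h}\leq\upsilon|h|^2$, where
\begin{equation}\label{eq:ups}
\upsilon=\rho^{-2}\Big(1+C_*\frac{1+u}{N\rho^2}\Big)
\end{equation}
for some constant $C_*$.
\end{lemma}
\begin{proof}
Write $F_i=\ip{Q_iX,X}$ with $Q_i$ symmetric, and let $J_\alpha$ be the skew-symmetric generators of $\TT$. The normals $n_i=Q_iX$ are orthogonal to the fields $k_\alpha=J_\alpha X$. Let $D_{ij}$ and $G_{\alpha\beta}$ be the Gram matrices of these two families. On $M_{B,m}$, the function $|X|^2$ is comparable to $N\rho^2$. By admissibility, homogeneity, and compactness, $D$ and $G$ are bounded below by $|X|^2/C$. The projection onto the horizontal space is
\[
P=\Id-\sum D^{ij}n_i\otimes n_j-\sum G^{\alpha\beta}k_\alpha\otimes k_\beta.
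\]
For horizontal $v,v'$ and a $\TT$-invariant function $\phi$, the formulas of Gauss and O'Neill read
\begin{align}
\Rm(v,v',v,v')&=\sum D^{ij}\big(\ip{Q_iv,v}\ip{Q_jv',v'}-\ip{Q_iv,v'}\ip{Q_jv,v'}\big)\label{eq:rm}\\
&\qquad+3\sum G^{\alpha\beta}\ip{J_\alpha v,v'}\ip{J_\beta v,v'},\notag\\
\nabla\nabla\phi(v,v)&=\partial^2\phi(v,v)-\sum D^{ij}\ip{n_j,\partial\phi}\ip{Q_iv,v},\label{eq:hess}
\end{align}
where $\partial$ is the Euclidean derivative. Put
\[
\tau_j=\frac{t_j}2-\tr(PQ_j)=2\gamma_{jj}-2+\tr\big((\Id-P)Q_j\big).
\]
For $f_0=|X|^2/4$, it follows that, on horizontal vectors,
\begin{equation}\label{eq:E}
\Rc+\nabla\nabla f_0-\frac{\gb}2=-\sum D^{ij}\big(\tau_jQ_i+Q_iPQ_j\big)-3\sum G^{\alpha\beta}J_\alpha PJ_\beta.
\end{equation}
If $\Pi_V$ is the projection onto $V$, we also find
\begin{equation}\label{eq:u}
\Delta_{f_0}u=-u+2\tr(P\Pi_V)+2\sum D^{ij}\tau_i\ip{B_jz,z}.
\end{equation}

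A linear field $v=QX$, with $Q$ of bounded operator norm, has $|v|\leq C|X|$ and $|\partial v|\leq C\sqrt N\leq C|X|$. So the entries of $D^{-1}$ and $G^{-1}$, and all their Euclidean derivatives, are $O(|X|^{-2})$. Likewise $\Id-P$, the $\tau_j$, and all their derivatives are $O(1)$. Covariant differentiation is Euclidean differentiation followed by $P$. Hence an ambient tensor $T$ induces a tensor on $M_{B,m}$ with
\begin{equation}\label{eq:ambient}
|\nabla^jT|\leq C_j\sum_{l\leq j}|\partial^lT|.
\end{equation}
Since $|Q_i|$ and $|J_\alpha|$ are $O(\sqrt N)$, the first four estimates follow from \eqref{eq:rm}--\eqref{eq:ambient} with $f_0$ in place of $f$. The difference $f-f_0$ does not affect them, as its derivatives are $O(N^{-1/2})$ and it is supported where $u\leq CN$.

Finally, by \eqref{eq:rm}, $\Rm(h)$ is $\sum D^{ij}\ip{Q_j,h}Q_i$ plus terms of the forms $D^{ij}Q_ihQ_j$ and $G^{\alpha\beta}J_\alpha hJ_\beta$, which are $O(|X|^{-2}|h|)$. The Gram matrix of the tensors $PQ_iP$ is $N\Id+O(1)$, and $D=2N\Id+O(1+u)$. So the operator norm of $2\Rm$ is at most $\min\{1+C(1+u)/N,\,C\rho^{-2}\}$, which gives \eqref{eq:ups}.
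\end{proof}

We next describe the invariant tensors on the region $|\zeta|\leq\zeta_0$, where no $x_i$ vanishes. Let $\Fc$ be the totally geodesic submanifold on which each $x_i$ lies in the first coordinate line. Parametrize it locally by
\[
(\theta,z)\in\mathfrak{p}\oplus V,\qquad\mathfrak{p}=\Big\{\theta\in\RR^{\Ic}:\sum\theta_ic_i=0\Big\},\qquad\arg x_i=\frac{\theta_i}{\sqrt{2N}}.
\]
Call a quantity \emph{regular} if it is a smooth function of $(\zeta,1/N,B)$ up to $1/N=0$. In these coordinates the metric of $\Fc$ is regular, and it is Euclidean at $(\zeta,1/N)=(0,0)$.

The normal bundle of $\Fc$ is the sum of the Hermitian complements $H_i\subset\CC^m$ of the $x_i$. By Schur's lemma, an invariant symmetric tensor has the form
\[
h=h^{\Fc}+\sum_ih_i\,\gb|_{H_i}.
\]
Its \emph{components} are the coefficients of $h^{\Fc}$ and the functions $\hat h_i=\sqrt{N-2}\,h_i$. They depend only on $z$, are equivariant under $\TT$ and $\Gamma$, and have norm comparable to $|h|$. The lift of $h$ is a combination of the tensors $N^{-1/2}\gb|_{H_i}$ and of products of the forms $dz$ and $\sqrt{2N}\,|x_i|^{-2}\ip{\sqrt{-1}\,x_i,dx_i}$, all of which have bounded Euclidean derivatives. So by \eqref{eq:ambient}, $|\nabla^jh|$ is controlled by the $z$-derivatives of the components of order at most $j$.

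For $v\in T\Fc$, write the $x_i$-part of its horizontal lift as $(a_i(v)+\sqrt{-1}\,b_i(v))x_i$. The derivative of the $\Un(m)^{\Ic}$-invariant extension of $v$ in a direction $e\in H_i$ is then $(a_i(v)+\sqrt{-1}\,b_i(v))e$. Put $\omega_i=a_i\otimes a_i+b_i\otimes b_i$. Tracing over the $H_i$ gives
\begin{equation}\label{eq:lap}
\begin{split}
(\Delta h)^{\Fc}&=\Delta^{\Fc}h^{\Fc}+(N-2)\sum_i\Big(\nabla_{a_i}h^{\Fc}-\{\omega_i,h^{\Fc}-h_i\gb\}\Big),\\
(\Delta h)_i&=\Delta^{\Fc}h_i+(N-2)\sum_j\ip{a_j,\nabla h_i}+2\ip{\omega_i,h^{\Fc}-h_i\gb}.
\end{split}
\end{equation}
The forms $\sqrt N\,a_i$ and $\sqrt N\,b_i$ are regular. On compact subsets of $V$, as $m\to\infty$,
\[
N\sum a_i\to-\frac12\sum B_iz,\qquad\nabla f\to\frac12\Big(z-\sum B_iz\Big),\qquad N\sum\omega_i\to\frac12\Pi_{\mathfrak p},
\]
where $\Pi_{\mathfrak p}$ is the projection onto $\mathfrak p$. In terms of components, the coefficients coupling $h^{\Fc}$ to $\hat h_i$ in \eqref{eq:lap} and in $\Rm(h)$ are $O(N^{-1/2})$. Thus the coefficients of $L$ converge locally smoothly to those of the operator
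\begin{equation}\label{eq:Linf}
(L_\infty h)^{\Fc}=\Delta_0h^{\Fc}-\frac12\{\Pi_{\mathfrak p},h^{\Fc}\},\qquad
\widehat{(L_\infty h)}_i=\Delta_0\hat h_i+\hat h_i,
\end{equation}
where $\Delta_0=\Delta_V-\frac12z\cdot\partial_z$.

The operator $L_\infty$ is self-adjoint for the Gaussian weight $e^{-|z|^2/4}$, and $\Delta_0$ has eigenvalue $-j/2$ on the Hermite polynomials of degree $j$. So the equivariant kernel $\Kc$ of $L_\infty$ is parametrized by pairs $\mu=(\mu_0,\mu')$. Here $\mu_0$ is a $\Gamma$-invariant block-diagonal Hermitian endomorphism of $V$, and $\mu'=(\mu_i)\in\Hc$. The corresponding element is
\[
h^{\Fc}=\mu_0,\qquad\hat h_i=\mathsf H(\mu_i):=\ip{\mu_iz,z}-2\tr\mu_i.
\]

For $g=\gb+h$, let $\xi(h)=\tr_g(\nabla^g-\nabla^{\gb})$ be the DeTurck vector field, and set
\[
\Ec(h)=-2\Rc(g)+\Lc_{\xi(h)-\nabla f}\,g+g.
\]
With $\check h=\gb^{-1}-g^{-1}$, Lemma 2.1 of \cite{Shi} gives
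\begin{equation}\label{eq:deturck}
\begin{split}
\Ec(h)&=Lh-2E-\{h,E\}+\Qc(h),\\
\Qc(h)&=-\check h^{ab}\nabla_a\nabla_bh+\{g,\Rm(\check h)\}-2\Rm(h)+g^{-1}*g^{-1}*\nabla h*\nabla h.
\end{split}
\end{equation}
In the last term, each $g^{-1}$ joins one factor $\nabla h$ to the other. Expanding $g^{-1}$, we see that $\Qc(h)$ is a convergent series of $*$-products. Each is at least quadratic in $h$ and contains a derivative of $h$ or a factor of $\Rm$.

The next proposition explains where the map $\Psi$ comes from.

\begin{proposition}\label{prop:error}
There is an invariant $h_0$, supported in $|\zeta|\leq\zeta_0$ and depending smoothly on $B$, such that
\begin{equation}\label{eq:error}
|\nabla^jh_0|\leq C_jN^{-1},\qquad|\nabla^j\Ec(h_0)|\leq C_jN^{-3/2}(1+u)\rho^{-4}.
\end{equation}
As $m\to\infty$, the components of $N^{3/2}\Ec(h_0)$ converge, locally uniformly in $(z,B)$. The limit of the $i$th is $-\mathsf H(\Psi_i(B))$ plus a constant.
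\end{proposition}
\begin{proof}
By \eqref{eq:hess} and \eqref{eq:E}, the quantities $NE^{\Fc}$ and $NE_i$ are regular. Write $\ip A=\ip{A\zeta,\zeta}$ and $K_i=\sum_j\gamma_{ij}^2B_j-S_i$, and compute modulo $O(|\zeta|^4+1/N)$. Since $|x_i|^2/2N=1-\ip{B_i}$, we have
\begin{align*}
2ND^{ij}&=\delta_{ij}(1+\ip{B_i})-\ip{B_iB_j},\\
2N\sum G^{\alpha\beta}c_{i\alpha}c_{i\beta}&=\gamma_{ii}+\ip{K_i},\\
\sum D^{jl}\ip{Q_in_j,n_l}&=1-\ip{B_i^2}+\sum_j\ip{B_jB_iB_j},\\
\sum G^{\alpha\beta}\ip{Q_ik_\alpha,k_\beta}&=\gamma_{ii}+\ip{K_i-\gamma_{ii}B_i+\Lambda B_i}.
\end{align*}
The function $\tau_i$ is $2\gamma_{ii}-2$ plus the sum of the last two lines, so its constant term is $3\gamma_{ii}-1$. Restricting \eqref{eq:E} to $H_i$, and using \eqref{eq:hess} for $f-f_0$, we obtain
\begin{align*}
2NE_i&=-2N\sum_jD^{ij}\tau_j-2ND^{ii}+3\big(\gamma_{ii}+\ip{K_i}\big)+\ip{B_i\Xi}\\
&=\Big\langle2B_i^2+2\Lambda B_i+2K_i-2\gamma_{ii}B_i-\sum_j(B_jB_iB_j+B_iB_j^2)\Big\rangle\\
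&=2\ip{\Psi_i(B)}.
\end{align*}

Now consider $NE^{\Fc}$ at $(\zeta,1/N)=(0,0)$. Its $V$-block vanishes, since \eqref{eq:E} contributes $\Xi/2$ and $f-f_0$ contributes $-\Xi/2$. Its mixed block vanishes by $\TT$-equivariance. What remains is a symmetric form $\Theta$ on $\mathfrak p$. Let $h_0$ have $h_0^{\Fc}=-2\chi\Theta/N$ and no other components.

By \eqref{eq:rm} and \eqref{eq:lap}, both $N(Lh_0)^{\Fc}$ and $N^2(Lh_0)_i$ are regular, and the former equals $2\Theta$ at $(0,0)$. So $N(Lh_0-2E)^{\Fc}$ is regular and vanishes at $(0,0)$. Likewise $N(Lh_0-2E)_i$ is regular and equals $-2\ip{\Psi_i(B)}+O(|\zeta|^4+1/N)$. Taylor's theorem now proves the assertions for $Lh_0-2E$ on $|\zeta|\leq\zeta_0$. The remaining terms $\{h_0,E\}$ and $\Qc(h_0)$, and their derivatives, are $O(N^{-2}(1+u))$. On $|\zeta|\geq\zeta_0$, the estimate \eqref{eq:error} is part of Lemma \ref{lem:geom}.
\end{proof}

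\section{The correction to an exact soliton}
We will invert $L$ in a space which allows growth slightly faster than that of $\Kc$ out to $u\approx N$, and no growth beyond. Let $w=((1+u)/\rho^2)^{5/4}$, so that $1\leq w\leq N^{5/4}$. For invariant symmetric tensors, set
\[
\|v\|_{\Xc}=\|w^{-1}v\|_{5/2}+\|w^{-1}\rho^{1/2}\nabla v\|_{5/2},\qquad
\|S\|_{\Yc}=\|w^{-1}\rho^{1/2}S\|_{3/2}.
\]
Lemma \ref{lem:geom} bounds the derivatives of $\log w$ and $\log\rho$. Hence $\|\Ec(h_0)\|_{\Yc}\leq CN^{-3/2}$ by \eqref{eq:error}.

Fix a cutoff $\chi_0(u)\geq0$, equal to $1$ near $0$ and supported in $u\leq1$. For $\mu\in\Kc$, put
\[
\eta_\mu=\frac{\chi_0}2\nabla\ip{\mu_0z,z},\qquad
Z'(\mu')=\chi_0\sum_i\frac{\mathsf H(\mu_i)}{\sqrt{N-2}}\,\gb|_{H_i},\qquad
Z(\mu)=\Lc_{\eta_\mu}\gb+Z'(\mu').
\]
Then $\|Z(\mu)\|_{\Yc}\leq C|\mu|$. The components of $Z(\mu)$ converge to a limit $Z_\infty(\mu)$. Its $\Fc$-part is the Lie derivative of the Euclidean metric along $\chi_0\mu_0z$, and its $i$th component is $\chi_0\mathsf H(\mu_i)$.

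Let $\Pi_{\Kc}$ be the Gaussian orthogonal projection onto $\Kc$. The map $\Pi_{\Kc}Z_\infty$ acts on $\mu_0$ and $\mu'$ separately. It is a positive multiple of the identity on $\mu_0$, by an integration by parts, and it is positive definite on $\mu'$. In particular, it is invertible.

\begin{proposition}\label{prop:linear}
For large $m$ and each $S\in\Yc$, there is a unique $(v,\mu)\in\Xc\times\Kc$ such that
\[
Lv=S+Z(\mu),\qquad\Pi_{\Kc}(\chi_0v)=0.
\]
It satisfies $\|v\|_{\Xc}+|\mu|\leq C\|S\|_{\Yc}$.
\end{proposition}
\begin{proof}
We begin with some barriers. If $\psi=\psi(u)>0$ and $p=u\psi'/\psi$, then Lemma \ref{lem:geom} gives, for $u\geq1$,
\[
\frac{\Delta_f\psi}\psi=-p+O\Big(\frac{|p|+p^2+|up'|}u\Big).
\]
For $\psi=w\exp(-4(C_*+1)\rho^{-1/2})$, which is comparable to $w$, we have
\[
p=\frac54\cdot\frac{N-1}N\cdot\frac u{1+u}\,\rho^{-2}+(C_*+1)\frac uN\rho^{-5/2}.
\]
Both $p$ and $up'$ are $O(\rho^{-1/2})$, and $\rho^{-1/2}\leq\rho^{-2}+(u/N)\rho^{-5/2}$. Comparing with \eqref{eq:ups}, we find a constant $u_0>1$ such that, for large $m$,
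\begin{equation}\label{eq:barrier}
(\Delta_f+\upsilon)\psi\leq-\frac1{10}\rho^{-1/2}\psi\quad\text{on }\{u\geq u_0\}.
\end{equation}
Fix a constant $k>\sup\upsilon+1$. After enlarging $u_0$, we also have there
\begin{equation}\label{eq:barrier2}
(\Delta_f+\upsilon)(1+u)^k\leq0,\qquad\Big(\Delta_f-\frac12\Big)(w\rho^{-1/2})\leq-\frac18w\rho^{-1/2}.
\end{equation}
The second inequality holds because $p\geq-1/4$ for the function $w\rho^{-1/2}$.

Let $v$ be a bounded solution of $Lv=S+Z(\mu)$, and put
\[
A=\|S\|_{\Yc}+|\mu|+\sup_{u\leq u_0}|v|.
\]
Where $v\neq0$ and $u\geq u_0$, we have $(\Delta_f+\upsilon)|v|\geq-|S|$. Apply the maximum principle to $|v|/(\psi+\delta(1+u)^k)$ and let $\delta\to0$. This gives $|v|\leq CAw$. Proposition \ref{prop:schauder}, applied to $w^{-1}v$, then gives $\|w^{-1}v\|_{5/2}\leq CA$. By \eqref{eq:comm} and Lemma \ref{lem:geom}, it follows that
\[
\Big\|w^{-1}\rho^{1/2}\Big(\Delta_f-\frac12\Big)\nabla v\Big\|_{1/2}\leq CA.
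\]
The same maximum principle, with the barriers \eqref{eq:barrier2}, now gives $|\nabla v|\leq CAw\rho^{-1/2}$. Applying Proposition \ref{prop:schauder} to $w^{-1}\rho^{1/2}\nabla v$, we conclude that
\begin{equation}\label{eq:apriori}
\|v\|_{\Xc}\leq CA.
\end{equation}

Suppose that the estimate in the proposition fails. By \eqref{eq:apriori}, there is then a sequence of solutions with $m\to\infty$, $\|S\|_{\Yc}\to0$, and $|\mu|+\sup_{u\leq u_0}|v|=1$. The components of $v$ are bounded by $C(1+u)^{5/4}$. By interior estimates on $V$, they subconverge to a solution of $L_\infty v=Z_\infty(\mu)$ of polynomial growth. Applying $\Pi_{\Kc}$ shows that $\mu=0$. Then $v\in\Kc$, and $\Pi_{\Kc}(\chi_0v)=0$ forces $v=0$. This contradicts the normalization, and proves both the estimate and uniqueness.

For existence, fix $m$. Choose a compactly supported invariant function $\vartheta\geq0$ so large that the barrier inequalities for $\psi$ and $(1+u)^k$ hold everywhere when $\upsilon$ is replaced by $\upsilon-\vartheta$. Solving Dirichlet problems on an exhaustion, and arguing as for \eqref{eq:apriori}, we obtain a bounded inverse $(L-\vartheta)^{-1}:\Yc\to\Xc$. Our problem is equivalent to
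\[
v=(L-\vartheta)^{-1}\big(S+Z(\mu)-\vartheta v\big),\qquad\mu=\mu-\Pi_{\Kc}(\chi_0v).
\]
The right-hand sides depend compactly on $(v,\mu)$, so existence follows from uniqueness by the Fredholm alternative.
\end{proof}

We can now put these pieces together.

\begin{proof}[Proof of Theorem \ref{thm:exist}]
For each $B$, we first solve
\begin{equation}\label{eq:modified}
\Ec(h_0+v)-\Lc_{\eta_\mu}(\gb+h_0+v)=Z'(\mu'),\qquad\Pi_{\Kc}(\chi_0v)=0.
\end{equation}
By \eqref{eq:deturck}, the first equation is $Lv=Z(\mu)-\Ec(h_0)-\mathcal N(v,\mu)$, where
\[
\mathcal N(v,\mu)=\Qc(h_0+v)-\Qc(h_0)-\{v,E\}-\Lc_{\eta_\mu}(h_0+v).
\]
Consider the ball $\|v\|_{\Xc}+|\mu|\leq C_1N^{-3/2}$. Since $w\leq N^{5/4}$, we have on this ball
\[
\|h_0+v\|_{5/2}+\|\rho^{1/2}\nabla(h_0+v)\|_{5/2}\leq C(C_1)N^{-1/4}.
\]
Each term of $\Qc$ contains a derivative or a factor of $\Rm$, which supplies the decay $\rho^{-1/2}$ required in $\Yc$. By the product estimate and Lemma \ref{lem:geom}, $\mathcal N$ therefore maps the ball to $\Yc$ with Lipschitz constant $O(N^{-1/4})$. Also $\mathcal N(0,0)=0$. For a suitable $C_1$ and large $m$, Proposition \ref{prop:linear} and the contraction principle give a unique solution of \eqref{eq:modified} in the ball.

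For fixed $m$, the parameter $\mu$ depends continuously on $B$. Indeed, along a convergent sequence of tuples the manifolds converge locally smoothly. The solutions subconverge locally to a solution in the closed ball, which is unique.

Now let $m\to\infty$ along any convergent sequence of tuples, with limit $B$. Then $N^{3/2}\mathcal N\to0$ in $\Yc$. So $N^{3/2}(v,\mu)$ subconverges to a solution, of polynomial growth, of
\[
L_\infty v_\infty=Z_\infty(\mu_\infty)-\lim N^{3/2}\Ec(h_0).
\]
Apply $\Pi_{\Kc}$ and use Proposition \ref{prop:error}. We find that $\mu'_\infty=\mathcal A\Psi(B)$ for a fixed invertible endomorphism $\mathcal A$ of $\Hc$. Thus the continuous maps $B\mapsto N^{3/2}\mu'$ converge uniformly to $\mathcal A\Psi$. Since $B^\circ$ is a nondegenerate zero of this limit, Brouwer degree provides $B^m\to B^\circ$ at which $\mu'=0$.

For this tuple, $g=\gb+h_0+v$ satisfies
\[
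\Rc(g)+\frac12\Lc_{\nabla f+\eta_\mu-\xi(h_0+v)}\,g=\frac g2,
\]
and $|g-\gb|\leq CN^{-1/4}$. It is smooth by elliptic regularity, and it is complete. Its curvature is $O(\rho^{-1/2})$ at infinity. The vector field has at most linear growth, so it too is complete. By Theorem 1.2 of \cite{Nab}, a complete shrinking soliton of bounded curvature is a gradient soliton. Hence $g$ is a shrinker metric.
\end{proof}

\section{The choice of the quadrics}
We turn to Proposition \ref{prop:design}. From now on each block is $\CC$ or $\CC^2$, and $\Gamma$ is the group in part (1) of that proposition. Write $p_\alpha=|z_\alpha|^2$. On a block $\CC^2$, also write $y_\alpha^j=\ip{\sigma_jz_\alpha,z_\alpha}$. Then
\begin{equation}\label{eq:hopf}
p_\alpha^2=(y^1_\alpha)^2+(y^2_\alpha)^2+(y^3_\alpha)^2,
\end{equation}
and the functions $p_\alpha$ and $y^j_\alpha$ separate the orbits of $\TT$ in $V$. The generator $\sigma_1$ reverses the signs of $y^2_\alpha$ and $y^3_\alpha$, and $\sigma_2$ those of $y^1_\alpha$ and $y^3_\alpha$.

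Call an equivariant tuple $W=(W_i)_{i\in I}$ \emph{elementary} if the forms $\ip{W_iz,z}$ in each $\Gamma$-orbit are of one of two types. The first is a single linear combination of the $p_\beta$. The second is a pair $\pm ay_\alpha^j+\sum_{\beta\neq\alpha}a_\beta p_\beta$ with $a\neq0$. We first show that every such tuple can be approximated, up to scale, by part of a zero of $\Psi$.

\begin{lemma}\label{lem:zeros}
Let $W$ be elementary. There is a finite set $\Ic\supset I$, with $\Gamma$ acting trivially on $\Ic\setminus I$, with the following property. For every $\delta>0$ there are weights $c_i$, a number $\kappa>1/\delta$, and a nondegenerate zero $B$ of $\Psi$ such that
\[
|B|<\delta,\qquad|\kappa B_i-W_i|<\delta\ \text{ for }i\in I,\qquad B_i<0\ \text{ for }i\notin I.
\]
The weights indexed by $\Ic\setminus I$ include $e_1,\ldots,e_d$ and $2q+1$ copies of $(2,\ldots,2)$.
\end{lemma}
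\begin{proof}
Write $W_i|_{V_\alpha}=w_{i\alpha}\iota_{i\alpha}$, where $w_{i\alpha}\geq0$ and $\iota_{i\alpha}$ is a Hermitian involution, taken to be $-\Id$ if $w_{i\alpha}=0$. For large $R$, set $c_{i\alpha}=\lfloor Rw_{i\alpha}\rfloor+1$. Adjoin indices with the weights listed in the statement, and set $\iota_{i\alpha}=-\Id$ for these. Call all the indices introduced so far \emph{light}.

Let $U$ be a rational $d\times d$ matrix with positive entries which is close to the identity. Adjoin $d$ \emph{heavy} indices $\beta=1,\ldots,d$ with weights $c_\beta=kU^{-1}e_\beta$, where $k$ is a large integer which clears the denominators. Then
\[
\Big(\sum c_ic_i^\top\Big)^{-1}=k^{-2}U^\top U+O(k^{-4}).
\]
So for heavy $\beta,\beta'$ and light $i$,
\begin{gather*}
(c_\beta,e_\alpha)_0=k^{-1}U_{\beta\alpha}+O(k^{-3}),\qquad\gamma_{\beta i}=k^{-1}(Uc_i)_\beta+O(k^{-3}),\\
\gamma_{\beta\beta'}=\delta_{\beta\beta'}+O(k^{-2}).
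\end{gather*}
All products $(\cdot,\cdot)_0$ among the light weights and the $e_\alpha$ are $O(k^{-2})$.

Substitute $B_\beta=k^{-1}\tilde B_\beta$ and $B_i=k^{-3/2}\tilde B_i$ in \eqref{eq:psi}. As $k\to\infty$, we have on $V_\alpha$, as polynomials in $\tilde B$,
\[
k^2\Psi_\beta\to\tilde B_\beta^2-U_{\beta\alpha}^2,\qquad
k^3\Psi_i\to\tilde B_i^2+\sum_\beta(Uc_i)_\beta^2\tilde B_\beta.
\]
The limiting system has the equivariant zero
\[
\tilde B_\beta|_{V_\alpha}=-U_{\beta\alpha},\qquad
\tilde B_i|_{V_\alpha}=\Big(\sum_\beta(Uc_i)_\beta^2U_{\beta\alpha}\Big)^{1/2}\iota_{i\alpha},
\]
all of whose members are invertible.

An equivariant variation $\dot B_i$ commutes with the stabilizer of $i$ in $\Gamma$. So it is scalar on each block where $\iota_{i\alpha}$ is scalar, and it lies in the span of $\Id$ and $\iota_{i\alpha}$ otherwise. For heavy indices it is scalar on every block. Thus $\{\tilde B_i,\dot B_i\}=2\tilde B_i\dot B_i$ in all cases. The linearization is therefore triangular with invertible diagonal, and the zero persists as a nondegenerate zero for large $k$.

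As $U\to\Id$, we have $\tilde B_i|_{V_\alpha}\to c_{i\alpha}\iota_{i\alpha}$. To finish, put $\kappa=k^{3/2}/R$ and choose $R$, $U$, and $k$, in that order.
\end{proof}

We will use the following fact about semialgebraic neighborhoods twice; compare \cite{Dur}.

\begin{lemma}\label{lem:semialg}
Let $\phi\geq0$ be a continuous semialgebraic function on a compact semialgebraic set. For small $t$, the set $\{\phi\leq t\}$ deformation retracts onto $\{\phi=0\}$, along paths whose lengths tend uniformly to zero with $t$.
\end{lemma}
\begin{proof}
By semialgebraic triviality and triangulation \cite[Chapter 9]{BCR}, the set $\{\phi\leq t_0\}$ is a mapping cylinder neighborhood of $\{\phi=0\}$ for some $t_0>0$. That is, there is a continuous semialgebraic map $\Phi:\{\phi=t_0\}\times[0,t_0]\to\{\phi\leq t_0\}$ with $\phi(\Phi(x,t))=t$ which restricts, for $t>0$, to a homeomorphism onto $\{0<\phi\leq t_0\}$. This gives the retraction. The diameters of the paths $\Phi(x,\cdot)|_{[0,t]}$ tend uniformly to zero. So do their lengths, because in a semialgebraic family each coordinate has a bounded number of intervals of monotonicity.
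\end{proof}

Linear inequalities in the $p_\alpha$ alone would only cut out convex sets. The relation \eqref{eq:hopf} lets us require in addition that at least one of two given variables be small, and this is enough to describe a flag complex.

\begin{proof}[Proof of Proposition \ref{prop:design}]
We will choose a triangulation and then parameters $\epsilon$, $\lambda$, $t$, and $\delta$. The words ``close'' and ``short'', and the symbol $o(1)$, refer to errors which can be made arbitrarily small by making these choices in this order.

\emph{Step 1: a flag complex.} By \cite{Nash}, $Y$ embeds isometrically in an arbitrarily small ball of a Euclidean space. A small Euclidean ball embeds isometrically in a Clifford torus. After a rotation, we may therefore assume that $Y$ lies in the open positive orthant $O$ of a unit sphere $S^n$. Squaring the coordinates identifies $O$ with an open simplex.

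Choose a smooth triangulation $K$ of $Y$ whose secant map $l:K\to O$ is close to the inclusion in the piecewise $C^1$ sense \cite[Theorem 9.6]{Mun}. Keep the map $l$ and replace $K$ by its barycentric subdivision. Then $K$ is a flag complex. Thus, if $\Delta$ is the simplex spanned by all its vertices,
\[
K=\{s\in\Delta:s_vs_{v'}=0\text{ whenever }\{v,v'\}\text{ is not an edge}\}.
\]
Let $q\geq1$ be the number of non-edges. The map $l$ extends to a linear map $(l_0,\ldots,l_n)$ with positive coefficients. For $\epsilon<1/2$, put
\[
K_\epsilon=\{s\in\Delta:(s_v+\epsilon)(s_{v'}+\epsilon)\leq2\epsilon\text{ for all non-edges }\{v,v'\}\}.
\]
Each of these inequalities says that $\epsilon$ is at least the smaller root of the polynomial $\epsilon^2-(2-s_v-s_{v'})\epsilon+s_vs_{v'}$. By Lemma \ref{lem:semialg}, $K_\epsilon$ retracts to $K$ along short paths.

\emph{Step 2: the quadrics.} Take a block $\CC$ for each $j=0,\ldots,n$, a block $\CC$ for each vertex $v$, and a block $\CC^2$ for each non-edge $e$. If there are $n'$ vertices, define the forms
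\[
r_v=\frac{p_v}\lambda,\qquad\nu=\frac{\sum_vr_v}{1+n'\epsilon},\qquad b=2\sqrt\epsilon\,\nu.
\]
Impose the conditions
\begin{equation}\label{eq:cond1}
p_j=l_j(r),\qquad r_v\geq\epsilon\nu,
\end{equation}
and, for each non-edge $e=\{v,v'\}$,
\begin{equation}\label{eq:cond2}
\begin{gathered}
p_e=\lambda(r_v+r_{v'}+b),\qquad y_e^3=0,\\
|y^1_e|\leq\lambda(r_v+b),\qquad|y^2_e|\leq\lambda(r_{v'}+b).
\end{gathered}
\end{equation}
Let $P_0$ be the set of nonzero solutions modulo $\TT$ and dilations, regarded as a subset of $\{|z|=1\}/\TT$.

A nonzero solution has $\nu>0$, and none of its blocks vanishes. Normalize it by $\nu=1$. Then $r_v=s_v+\epsilon$ with $s\in\Delta$. By \eqref{eq:hopf}, the conditions \eqref{eq:cond2} can be satisfied if and only if
\[
(r_v+b)^2+(r_{v'}+b)^2\geq(r_v+r_{v'}+b)^2,
\]
that is, if and only if $r_vr_{v'}\leq2\epsilon$. In that case neither $y_e^1$ nor $y_e^2$ can vanish, since each is smaller than $p_e$ in absolute value. For each choice of their signs, the solutions form a closed circular arc, possibly a point, whose endpoints depend smoothly on $s$.

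It follows that $P_0$ has $4^q$ components, permuted simply transitively by $\ZZ_2^{2q}$. Each component maps onto $K_\epsilon$, with products of arcs as fibers. Fix a component, and let $\sigma:Y=K\to P_0$ be the section given by the midpoints of the arcs.

Let $\pi(z)$ be the point of $Y$ nearest to the unit vector in the direction of $(|z_0|,\ldots,|z_n|)$. On $P_0$, this vector is close to $Y$ and the other blocks have size $O(\sqrt\lambda)$. So $\pi$ is defined near $P_0$, and $|d\pi|\leq1+o(1)$ there in operator norm. For the same reason, our component has the following property.
\begin{enumerate}
\item[($*$)] The map $\sigma$ is $(1+o(1))$-Lipschitz, $\pi\circ\sigma$ is close to the identity, and every point is joined to $\sigma(Y)$ by a short path within the component.
\end{enumerate}
Together with the bound on $d\pi$, property ($*$) implies that $\pi$ is an $o(1)$-approximation for the intrinsic distance. The component deformation retracts onto $\sigma(Y)$, so $\pi$ is also a homotopy equivalence.

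\emph{Step 3: transversality.} Write \eqref{eq:cond1} and \eqref{eq:cond2} as an elementary system of inequalities $\phi_i\leq0$, $i\in I$, using two inequalities for each equation and each absolute value. Replace $\phi_i$ by $\phi_i-t\kappa_i\nu$, where the numbers $\kappa_i>0$ are constant on $\Gamma$-orbits. The new system $W$ is again elementary. Let $P$ be its set of nonzero solutions modulo $\TT$ and dilations.

We still have $\nu>0$ on $P$. Apply Lemma \ref{lem:semialg} to $\max_i(\phi_i/\kappa_i)_+$ on $\{\nu=1\}$, in the variables $(p,y)$. For small $t$, it shows that $P$ retracts to $P_0$ along short paths. In particular, no block vanishes on $P$, and the conclusions of Step 2 hold for $P$ as well.

The sum of the two forms of $W$ in a $\Gamma$-pair is at most $-2t\kappa_i\nu$. So they cannot both attain equality in (A1), and we need only consider sets $I'\subset I$ which meet each orbit at most once. By Sard's theorem, we can choose $\kappa_i$ and an arbitrarily small $t$ so that $(t\kappa_i)_{i\in I'}$ is a regular value of $(\phi_i)_{i\in I'}$ on $\{\nu=1\}$ for every such $I'$. This gives (A1) at level zero. Next multiply the $W_i$ by positive numbers which are constant on orbits; this does not change $P$. By Sard's theorem again, for almost every choice $(1,\ldots,1)$ is a regular value of each $(\ip{W_iz,z})_{i\in I'}$. This gives (A1) at positive levels.

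\emph{Step 4: the cross-section.} Let $B^\circ$ be given by Lemma \ref{lem:zeros}. For small $\delta$ it is admissible, and (1) and (2) hold. Let $B$ be any tuple satisfying the strict inequalities of that lemma, and describe $\Sigma_{B,m}$ using the normalization $|z|=1$.

For $i\notin I$, write $x_i=(-\ip{B_iz,z})^{1/2}x_i'$ with $|x_i'|=1$. For $i\in I$, write $x_i=\kappa^{-1/2}x_i'$. The remaining equations become
\[
|x_i'|^2+\ip{\kappa B_iz,z}=0,\qquad i\in I.
\]
Condition (A1) holds along the segment from $(\kappa B_i)_{i\in I}$ to $W$. Hence $\Sigma_{B,m}$ is isotopic, within the domain of $\pi$, to the manifold $\Sigma'_m$ defined by $W$ in the same way. The map $\Sigma'_m\to P$ is onto, and its fibers are products of spheres $S^{2m-1}$ and points. By Smale's theorem \cite{Sma}, a surjection of compact polyhedra with locally contractible, $(2m-2)$-connected fibers induces bijections on $\pi_j$ for $j\leq2m-2$. This proves the topological assertions in (3).

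Since $|x|\leq C\sqrt\delta\,|z|$, the bound $|d\pi|\leq1+o(1)$ holds on $\Sigma_{B,m}$. It remains to verify ($*$). Rotating the $x_i$ joins any point of $\Sigma_{B,m}$ to $\Sigma_{B,1}$ by a short path, so we may take $m=1$.

As $\delta\to0$, the manifold $\Sigma_{B,1}$ converges smoothly to $\Sigma_1'$ in the variables $(x',z)$. Its metric converges uniformly to the pullback of the metric of $P$. Where no $x_i'$ vanishes, $\Sigma'_1$ is a torus bundle over the set on which all the forms of $W$ are negative. This part of $\Sigma'_1$ is dense, and the short paths of Steps 2 and 3 starting in its image stay in that image, so they lift. The map $\sigma$ lifts too: take all the $x_i'$, and the first coordinate of each block of $z$, to be positive. Motion along the fibers has length zero in the limit. By compactness, ($*$) therefore holds on $\Sigma_{B,1}$ for small $\delta$. This completes the proof of (3).
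\end{proof}

\section{Isometries of the cone which do not extend}
The quotient in Section \ref{sec:setup} does not change the cone, but it does reduce the isometry group. This is all that is needed for our second theorem.

\begin{proof}[Proof of Theorem \ref{thm:isom}]
Let $M=M'/\ZZ_2^{2q}$ be as in the proof of Theorem \ref{thm:main}, and let $f$ now denote the potential of $(M',g)$. For any isometry $\phi$ of $M'$, the function $\phi^*f-f$ has vanishing Hessian. If it were not constant, $M'$ would split a line, and would be flat because its curvature decays. A complete flat shrinker is Euclidean, whereas $M'$ has $4^q$ ends. So every Killing field of $M'$ commutes with $\nabla f$.

We now argue as in Section 4 of \cite{KW2}. Such a field preserves each metric of the self-similar Ricci flow generated by $g$. By Proposition 2.1 of \cite{KW2}, these metrics converge on an end to the conical metric, and $\nabla f=\frac r2\partial_r$ there. The field therefore restricts to a Killing field of the cone which commutes with $r\partial_r$, that is, to a Killing field of $\Sigma$. This restriction is injective, so
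\[
\dim\Isom(M',g)\leq\dim\Isom(\Sigma,g_\Sigma).
\]

The Killing fields of $M$ are those of $M'$ which are invariant under $\ZZ_2^{2q}$. Choose an index $i$ and an element $\gamma\in\ZZ_2^{2q}$ with $\gamma i\neq i$. A nonzero element of $\mathfrak{su}(m)$, acting on $x_i$ alone, generates a Killing field of $M'$ which moves the line $[x_i]\in\CC P^{m-1}$. Its image under $\gamma$ acts on $x_{\gamma i}$ alone and does not move that line. So this field is not invariant, and $\dim\Isom(M,g)<\dim\Isom(M',g)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} S. Angenent and D. Knopf, \emph{Ricci solitons, conical singularities, and nonuniqueness}, Geom. Funct. Anal. \textbf{32} (2022).
\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem{BM} F. Bosio and L. Meersseman, \emph{Real quadrics in $\CC^n$, complex manifolds and convex polytopes}, Acta Math. \textbf{197} (2006).
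\bibitem{CD} P. Cannarsa and G. Da Prato, \emph{Infinite-dimensional elliptic equations with H\"older-continuous coefficients}, Adv. Differential Equations \textbf{1} (1996).
\bibitem{Cas} M. Cassorla, \emph{Approximating compact inner metric spaces by surfaces}, Indiana Univ. Math. J. \textbf{41} (1992).
\bibitem{CLY} B. Chow, P. Lu, and B. Yang, \emph{Lower bounds for the scalar curvatures of noncompact gradient Ricci solitons}, C. R. Math. Acad. Sci. Paris \textbf{349} (2011).
\bibitem{DW} A. Dancer and M. Wang, \emph{On Ricci solitons of cohomogeneity one}, Ann. Global Anal. Geom. \textbf{39} (2011).
\bibitem{Dur} A. Durfee, \emph{Neighborhoods of algebraic sets}, Trans. Amer. Math. Soc. \textbf{276} (1983).
\bibitem{FIK} M. Feldman, T. Ilmanen, and D. Knopf, \emph{Rotationally symmetric shrinking and expanding gradient K\"ahler--Ricci solitons}, J. Differential Geom. \textbf{65} (2003).
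\bibitem{KKM} N. Kapouleas, S. Kleene, and N. M. M{\o}ller, \emph{Mean curvature self-shrinkers of high genus: non-compact examples}, J. Reine Angew. Math. \textbf{739} (2018).
\bibitem{KW1} B. Kotschwar and L. Wang, \emph{Rigidity of asymptotically conical shrinking gradient Ricci solitons}, J. Differential Geom. \textbf{100} (2015).
\bibitem{KW2} B. Kotschwar and L. Wang, \emph{Isometries of asymptotically conical shrinking Ricci solitons}, arXiv preprint (2019).
\bibitem{LYZ} Y. Li, L. Yan, and W. Zhang, \emph{On the geometry of asymptotically conical Ricci shrinkers (I): weighted analysis}, arXiv:2610.39814.
\bibitem{Lun} A. Lunardi, \emph{Schauder theorems for linear elliptic and parabolic problems with unbounded coefficients in $\RR^n$}, Studia Math. \textbf{128} (1998).
\bibitem{Mun} J. Munkres, \emph{Elementary differential topology}, Ann. of Math. Studies \textbf{54}, Princeton Univ. Press, 1966.
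\bibitem{MW} O. Munteanu and J. Wang, \emph{Conical structure for shrinking Ricci solitons}, J. Eur. Math. Soc. \textbf{19} (2017).
\bibitem{Nab} A. Naber, \emph{Noncompact shrinking four solitons with nonnegative curvature}, J. Reine Angew. Math. \textbf{645} (2010).
\bibitem{Nash} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. \textbf{63} (1956).
\bibitem{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989).
\bibitem{Sma} S. Smale, \emph{A Vietoris mapping theorem for homotopy}, Proc. Amer. Math. Soc. \textbf{8} (1957).
\bibitem{Sto} M. Stolarski, \emph{Closed Ricci flows with singularities modeled on asymptotically conical shrinkers}, arXiv:2202.03386.
\bibitem{WZhu} F. Wang and X. Zhu, \emph{Singular K\"ahler--Ricci solitons and complete gradient shrinking K\"ahler--Ricci solitons on non-compact manifolds}, arXiv:2611.21051.
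\bibitem{WZ} M. Wang and W. Ziller, \emph{Einstein metrics on principal torus bundles}, J. Differential Geom. \textbf{31} (1990).
\bibitem{Yang} B. Yang, \emph{A characterization of noncompact Koiso-type solitons}, Internat. J. Math. \textbf{23} (2012).
\end{thebibliography}

\end{document}
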